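\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,mathrsfs,amssymb}
\def\tr{\mathop{\rm tr}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks[4]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Quasicrystal Hamiltonians beyond nearest neighbours]
{Zero-measure spectrum and singular density of states of quasicrystal
Hamiltonians beyond nearest neighbours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Sturm Hamiltonian with real hopping of any finite range and any
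non-zero coupling. Its spectrum is shown to be a Cantor set of Lebesgue measure
zero for almost every frequency and every hopping, and for every frequency and
almost every hopping. The second statement holds over all aperiodic subshifts
satisfying Boshernitzan's condition. Both have versions on strips of any width.
\end{abstract}

\maketitle

\section{Introduction}

The Sturm Hamiltonian is the standard model of an electron in a one-dimensional
quasicrystal. In this paper the electron may jump further than one site. We
study the operator on $\ell^2(\Z)$ given by
\begin{equation}\label{sturm}
(Hu)(n):=\sum_{k=1}^r t_k\big(u(n+k)+u(n-k)\big)+V(n)u(n),
\end{equation}
where the {\it hopping} $t_1,\dots,t_r$ is real, $t_r\neq0$, and
\begin{equation}\label{potential}
V(n)=\lambda\chi_{[1-\alpha,1)}(n\alpha+\theta \bmod 1).
\end{equation}
Here $\alpha\in(0,1)\setminus\Q$ is the {\it frequency}, $\lambda\in\R\setminus\{0\}$
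the {\it coupling} and $\theta$ the {\it phase}. The spectrum $\Sigma$ does not
depend on $\theta$ and is the support of the density of states measure (DOS).

For $r=1$ much is known. S\"ut\H{o} \cite{Su} (for the Fibonacci frequency) and
Bellissard, Iochum, Scoppola and Testard \cite{BIST} proved that $\Sigma$ is a
Cantor set of Lebesgue measure zero. This is the starting point of the dimension
theory of the spectrum and of the DOS, see \cite{DGY,LQW,CQ}. In particular, Qu
\cite{Q} showed that the DOS is exact upper and lower dimensional when $\alpha$
is of bounded type and $\lambda>20$. Band, Beckus and Loewy \cite{BBL} proved
that all gaps are open. Lenz \cite{Le} and Damanik and Lenz \cite{DL1} extended
the zero-measure theorem to a large class of potentials, defined as follows. A
minimal subshift $\Omega$ over a finite alphabet satisfies {\it Boshernitzan's
condition} if it has an invariant probability measure $\PP$ with
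\begin{equation}\tag{B}
\limsup_{n\to\infty}\ n\cdot\min\{\PP([w]): w\text{ a word of length $n$ in }\Omega\}>0,
\end{equation}
where $[w]$ is the cylinder of $w$. Such a subshift is uniquely ergodic \cite{Bo}.
Examples are all Sturmian subshifts, all primitive substitution subshifts and the
codings of almost all interval exchanges \cite{DL2}.

All these results use $2\times2$ transfer matrices. Nearest neighbour hopping on
a single chain is only an approximation, so one would like to know whether the
fractal spectrum belongs to the quasicrystal or to the approximation. For
$r\ge2$, or on a strip, there are several non-negative Lyapunov exponents, and on
the spectrum only the smallest has to vanish. Kotani's argument for finitely
valued potentials \cite{Ko} recovers the potential from its past. With the theory
of Kotani and Simon \cite{KS} this can be done when {\it all} exponents vanish on
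a set of positive measure, which is not enough here. We know of no zero-measure
theorem in this setting, apart from operators which reduce to scalar nearest
neighbour ones.

We prove the following.

\begin{thm}\label{main}
Let $H$ be given by \eqref{sturm} and \eqref{potential}. In each of the following
cases $\Sigma$ is a Cantor set of Lebesgue measure zero and the DOS is singular
continuous.

(i) The hopping and the coupling are arbitrary, and
\begin{equation}\label{arith}
\liminf_{q\to\infty,\ \gcd(q,r)=1}\ q\cdot\dist(q\alpha,\Z)=0 .
\end{equation}
This holds for almost every $\alpha$. In this case $H$ has purely singular
continuous spectrum for almost every $\theta$.

(ii) $\alpha$, $\lambda$ and $t_r$ are arbitrary, and $(t_1,\dots,t_{r-1})$ lies
outside a set of Lebesgue measure zero, which may depend on them. For $r=2$ this
set is at most countable.

(iii) $\alpha$ and $\lambda$ are arbitrary, $t_1=1$ and
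$\sum_{k\ge2}|t_k|(2|\lambda|+8)^{k-1}<1/4$.
\end{thm}

Part (ii) is a special case of a general theorem.

\begin{thm}\label{main-B}
Let $\Omega$ be an aperiodic minimal subshift over a finite subset of $\R$ which
satisfies {\rm (B)}. Fix $r\ge2$ and $t_r\ne0$. For almost every
$(t_1,\dots,t_{r-1})$, the operators \eqref{sturm} with $V\in\Omega$ have a Cantor
spectrum of Lebesgue measure zero. For $r=2$ there are at most countably many
exceptional values of $t_1$.
\end{thm}

Next consider the strip $\Z\times\{1,\dots,b\}$. Let $\mathsf K$ be the
$b\times b$ Jacobi matrix with real diagonal $(c_1,\dots,c_b)$ and off-diagonal
entries $1$. Let $\Lambda:={\rm diag}(\lambda_1,\dots,\lambda_b)$ be real, and
define on $\ell^2(\Z,\C^b)$
\begin{equation}\label{strip}
(Hu)(n):=u(n+1)+u(n-1)+\big(\mathsf K+\chi_{[1-\alpha,1)}(n\alpha+\theta\bmod1)\Lambda\big)u(n).
\end{equation}

\begin{thm}\label{main-strip}
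(i) Assume that $\alpha$ is not of bounded type and that all $\lambda_i\ge0$. If
$\mathsf K$ has an eigenvector in $\ker\Lambda$, then the spectrum of \eqref{strip}
contains an interval. Otherwise it is a Cantor set of Lebesgue measure zero. The
second case occurs whenever $\lambda_1>0$.

(ii) Assume that all $\lambda_i\ne0$. For every irrational $\alpha$ and almost
every $(c_1,\dots,c_b)$, the spectrum of \eqref{strip} is a Cantor set of Lebesgue
measure zero.
\end{thm}

\begin{rem}{\rm
(i) Except in Theorem \ref{main} (iii), no parameter is assumed small or large.
For instance, for almost every $\alpha$ an arbitrarily weak Sturm potential on one
boundary row destroys all absolutely continuous spectrum of an arbitrarily wide strip.

(ii) Theorem \ref{main} (i) holds for every non-constant potential which depends on
finitely many letters of the Sturm sequence. Theorems \ref{thm-hopping} and
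\ref{thm-frequency} below are the general forms of the results.

(iii) We do not decide whether the exceptional set in Theorem \ref{main} (ii) is
empty when \eqref{arith} fails. In that case we also do not exclude eigenvalues.
}\end{rem}

The proof runs as follows. Over a subshift with (B), every gap between Lyapunov
exponents comes from a dominated splitting. So near an energy of the spectrum, the
solutions of slow growth form a holomorphic {\it central bundle}. If $\Sigma$ has
positive measure, Kotani's argument can be carried out in this bundle. It does not
recover the potential. It gives one identity, valid on a small open set of complex
energies, which says that a change of the future causes no reflection of slow
solutions. This identity is false for large parameters. The difficulty is that it
cannot simply be continued to them, since the central bundle disappears where
exponents collide.

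We pass this obstacle in two ways. For Theorem \ref{main-B} we make the hopping
complex as well. The Floquet multipliers of a periodic approximation can then be
moved at will, and we reach large parameters along a path without collisions. For
Theorem \ref{main} (i) we construct a polynomial in the energy which replaces the
Fricke--Vogt invariant. Its degree is $O(q)$ and its leading coefficient is bounded
below. The identity forces it to be superexponentially small on a disc, which is
impossible.

A few conventions: $u\cdot w=\sum_iu_iw_i$ is bilinear, $|Z|$ is the Lebesgue
measure of a set $Z$, and $a\sim a'$ means $a/a'\to1$. Positive constants $c,C$ may
change from line to line.

Sect.~\ref{sec-cocycle} treats dominated splittings, and Sect.~\ref{sec-kotani}
proves the identity. Sect.~\ref{sec-hopping} and Sect.~\ref{sec-frequency} contain
the two ways of contradicting it. The theorems above are deduced in
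Sect.~\ref{sec-proof}.

\section{Transfer matrices and dominated splittings}\label{sec-cocycle}

\subsection{The setting}

Fix $r,b\ge1$ and write $d:=rb$. Let $\Omega$ be an aperiodic minimal subshift over a
finite set of real symmetric $b\times b$ matrices, satisfying (B). Denote the shift by
$S$ and the integral with respect to $\PP$ by $\EE$. Two sequences {\it have the same
past} if they agree at all $n<0$. For $V\in\Omega$ define on $\ell^2(\Z,\C^b)$
\begin{equation}\label{general}
(H_Vu)(n):=\sum_{k=1}^rT_k\big(u(n+k)+u(n-k)\big)+\big(T_0+V(n)\big)u(n),
\end{equation}
where $T_0,\dots,T_{r-1}$ are diagonal matrices and $T_r=I$. They are real, except
that Sect.~\ref{sec-hopping} also uses the equation $H_Vu=zu$ for complex $T_k$.

By minimality the spectrum $\Sigma$ is independent of $V$. It is the support of the
DOS. The DOS has no atoms, because all eigenspaces are finite dimensional (see
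\cite{CL}). So if $|\Sigma|=0$, then $\Sigma$ is a Cantor set and the DOS is singular
continuous.

For a solution of $H_Vu=zu$ put $U(n):=(u(n-r),\dots,u(n+r-1))\in\C^{2d}$. Then
$U(n)=A_n(z,V)U(0)$, where $A:=A_1$ depends on $V$ only through $V(0)$. We identify
$u$ with $U(0)$. Define
$$
[u,w]_n:=\sum_{i<n\le j\le i+r}\big(u(i)\cdot T_{j-i}w(j)-u(j)\cdot T_{j-i}w(i)\big).
$$
This is the value at the $n$-th data of $u$ and $w$ of a fixed non-degenerate skew
form $[\cdot,\cdot]$ on $\C^{2d}$. For all sequences $u,w$,
\begin{equation}\label{green}
[u,w]_{n+1}-[u,w]_n=u(n)\cdot(H_Vw)(n)-(H_Vu)(n)\cdot w(n).
\end{equation}
Hence $A$ is symplectic, and its Lyapunov exponents
$\gamma_1\ge\dots\ge\gamma_{2d}$ satisfy $\gamma_{2d+1-j}=-\gamma_j$.

For real $T_k$ we also use the Hermitian form
$J(U,U'):=\frac1{2\ii}[U,\overline{U'}]$, and write $J(U):=J(U,U)$. It has signature
$(d,d)$, and $J(\overline U)=-J(U)$. By \eqref{green}, every solution satisfies
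\begin{equation}\label{current}
J(U(n+1))=J(U(n))-{\rm Im}\,z\ |u(n)|^2 .
\end{equation}

\subsection{Dominated splittings}

The cocycle is {\it dominated at $j$} if there is a continuous invariant splitting
$\C^{2d}=F_j(V)\oplus G_j(V)$ with $\dim F_j=j$, such that
$|A_nU'|\le Ce^{-cn}|A_nU|$ for all unit vectors $U\in F_j$, $U'\in G_j$ and all
$n\ge0$. Let $\Omega^{(N)}$ be the set of sequences all of whose words of length $N$
occur in $\Omega$. We use the following standard facts, see \cite{BG},
\cite[Appendix B]{BDV} and \cite{Ru,AJS}.

\smallskip
(D1) Domination at $j$ holds if some iterate has a strictly invariant field of
$j$-dimensional cones. It is equivalent to domination of $\wedge^jA$ at $1$. The space
$F_j(V)$ depends only on $V(n)$, $n<0$, and $G_j(V)$ only on $V(n)$, $n\ge0$. The spaces
for different $j$ are nested.

(D2) Domination persists for nearby values of the parameters $z,T_k$ and over
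$\Omega^{(N)}$ for large $N$. The spaces $F_j,G_j$ are jointly continuous and are
holomorphic in the parameters. Locally uniformly in the parameters,
$\dist(F_j(V),F_j(V'))\le Ce^{-cn}$ if $V=V'$ on $[-n,0)$, and
$\dist(G_j(V),G_j(V'))\le Ce^{-cn}$ if $V=V'$ on $[0,n]$.

(D3) Let $W$ be a summand of a dominated splitting and $\Pi$ the projection onto $W$
along the other summands. The sum of the exponents on $W$ is pluriharmonic. Its
derivative in a real parameter is ${\rm Re}\,\EE\tr(\Pi A^{-1}\dot A)$.
\smallskip

We also use Furman's theorem \cite{Fu}: over a uniquely ergodic system, a continuous
subadditive sequence satisfies $\sup f_n\le n\lim_k(\EE f_k/k)+o(n)$.

The next proposition is proved in \cite{DL1} for $SL(2,\R)$. We follow the same plan,
with an invariant cone in place of the avalanche principle of \cite{GS}.

\begin{prop}\label{domination}
If $\gamma_j>\gamma_{j+1}$, then the cocycle is dominated at $j$.
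\end{prop}

\begin{proof}
Write $B_n:=\wedge^jA_n$, $L:=\gamma_1+\dots+\gamma_j$ and $g:=\gamma_j-\gamma_{j+1}$.
Let $N\to\infty$ through lengths at which all cylinders have measure at least $c/N$,
and put $h:=\lfloor N/4\rfloor$.

\medskip
\noindent{\bf Claim:} $\log\|B_{2h}(V)\|\ge2hL-o(h)$ uniformly in $V\in\Omega$.

\noindent$\lhd$ Let $w$ be a word of length $2h$ in $\Omega$. Suppose that consecutive
occurrences of $w$ were always at distance at most $h$. By the theorem of Fine and Wilf
these distances would be multiples of the least period of $w$, and $\Omega$ would be
periodic. So some $V\in\Omega$ contains $w$ at position $0$ but not at the positions
$1,\dots,h$. Then the words $V|_{[-i,N-i)}$, $0\le i\le h$, are distinct and contain $w$.
Their cylinders have total measure at least $c/4$. On these cylinders Furman's theorem
gives
$$
\log\|B_N\|\le\log\|B_{2h}(w)\|+(N-2h)L+o(N).
$$
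Since $N^{-1}\log\|B_N\|\to L$ in probability, the claim follows.\hfill$\rhd$
\medskip

By the claim and Furman's theorem, $\log\|B_h\|=hL+o(h)$ and
$\log\|\wedge^2B_h\|\le h(2L-g)+o(h)$ uniformly. So $B_h/\|B_h\|=ef^*+R$, with unit
vectors $e(V),f(V)$ and $\|R\|\le e^{-gh+o(h)}$. The claim also gives
$|f(S^hV)^*e(V)|\ge\tau$ with $\tau=e^{-o(h)}$. Consider the cones
$\{U:|f(V)^*U|\ge\tau|U|/2\}$. The matrix $B_h(V)$ maps the cone at $V$ to within an
angle $O(\|R\|/\tau)=o(\tau)$ of the line $\C e(V)$, hence strictly into the cone at
$S^hV$. Now apply (D1).
\end{proof}

\begin{cor}\label{consequences}
(i) If $E\in\Sigma$, then $\gamma_d(E)=0$.

(ii) The exponents are continuous in the complex parameters $z,T_k$. Given a compact set
of parameters and $\eta>0$, there is a periodic potential, over the alphabet of $\Omega$,
whose exponents satisfy $|\gamma_j^{\rm per}-\gamma_j|<\eta$ on this set for all $j$.
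\end{cor}

\begin{proof}
(i) If $\gamma_d(E)>0$, the cocycle is dominated at $d$. By Furman's theorem $G_d$ is
uniformly contracted forward and $F_d$ backward. This exponential dichotomy makes
$H_V-E$ invertible.

(ii) At a given parameter, Proposition \ref{domination} yields a dominated splitting in
which each summand carries a single exponent $\chi$. By Furman's theorem there is an $n$
such that $|n^{-1}\log|A_nU|-\chi|<\eta/3$ for all unit vectors $U$ in each summand. By
(D2) this persists, with $\eta/2$, for nearby parameters and over $\Omega^{(N)}$ for
large $N$. Finally, $\Omega^{(N)}$ contains a periodic sequence: repeat the block between
two distant occurrences of a word of length $N$. Compactness finishes the proof.
\end{proof}

\subsection{Slow solutions}

Let $1\le m\le d$. We say that the cocycle {\it splits at level $m$} if it is dominated
at $d-m$, $d$ and $d+m$ (domination at $0$ and $2d$ is no condition). Then we write
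\begin{gather*}
E^u:=F_{d-m},\qquad E^c:=F_{d+m}\cap G_{d-m},\qquad E^s:=G_{d+m},\\
W^-:=E^c\cap F_d,\qquad W^+:=E^c\cap G_d,\qquad P:=E^u\oplus W^+ .
\end{gather*}
The first three spaces do not need domination at $d$. The spaces $W^\pm$ have dimension
$m$ and consist of the slow solutions which decay exponentially at $\pm\infty$.

Two Oseledets spaces are orthogonal for $[\cdot,\cdot]$ unless their exponents are
opposite. By continuity, for every $V\in\Omega$ the form pairs $E^u$ only with $E^s$, and
$W^+$ only with $W^-$. In particular it vanishes on $P$.

The space $F_d=E^u\oplus W^-$ is determined by the past. There is no reason why $P$
should be, and when it is we get a relation.

\begin{lem}\label{relation}
Assume that $V^+,V^-\in\Omega$ have the same past and $P(V^+)=P(V^-)$. Then for all
$\psi^+\in W^+(V^+)$ and $\psi^-\in W^+(V^-)$,
$$
\sum_{n\ge0}\psi^+(n)\cdot\big(V^+(n)-V^-(n)\big)\psi^-(n)=0 .
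$$
\end{lem}

\begin{proof}
We have $[\psi^+,\psi^-]_0=0$ because both data lie in $P$. Moreover
$[\psi^+,\psi^-]_n\to0$ as $n\to\infty$. Now sum \eqref{green} with $V=V^+$.
\end{proof}

\section{Kotani theory on the central bundle}\label{sec-kotani}

In this section the $T_k$ are real. Our aim is the following.

\begin{prop}\label{determinism}
If $|\Sigma|>0$, then there are $m\in\{1,\dots,d\}$ and a non-empty open set
$O\subset\{{\rm Im}\,z>0\}$ such that, for $z\in O$, the cocycle splits at level $m$ and
\begin{equation}\label{past}
P(z,V^+)=P(z,V^-)\quad\text{whenever $V^+,V^-\in\Omega$ have the same past.}
\end{equation}
\end{prop}

The proof adapts the arguments of \cite{Ko,KS}. A Kotani theory on two-dimensional
central bundles of quasi-periodic cocycles was developed by Ge, Jitomirskaya and You
\cite{GJY}.

Assume $|\Sigma|>0$. By Corollary \ref{consequences} (i) there is $m\ge1$ such that the
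set $Z$ of $E\in\Sigma$ with exactly $2m$ vanishing exponents has positive measure. Fix a
density point $E_0\in Z$. By Proposition \ref{domination}, the cocycle is dominated at
$d\pm m$ on a disc $D$ centred at $E_0$, which we shall shrink when needed. Let $D^+$ be
its upper half.

For $z\in D^+$, \eqref{current} shows that $A_{2r}$ maps the cone $\{J\le0\}$ strictly
into itself. So the cocycle splits at level $m$ on $D^+$. Again by \eqref{current}, $J$ is
positive on $W^+$ and on $\overline{W^-}$. For real $E\in D$ the spaces $E^u,E^c,E^s$ are
invariant under conjugation, and $J$ has signature $(m,m)$ on $E^c$.

\begin{lem}\label{chart}
For each $V^0\in\Omega$ there is an affine chart of the Grassmannian of $d$-planes,
depending only on the past of $V^0$, in which $P(z,V)$ and $\overline{F_d(z,V)}$ are
bounded for all $(z,V)\in D^+\times\Omega$ close to $(E_0,V^0)$.
\end{lem}

\begin{proof}
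Let $\mathcal K$ be the compact set of $d$-planes $X$ with $J\ge0$ on $X$ and
$$
F_{d-m}(E_0,V^0)\subset X\subset F_{d+m}(E_0,V^0).
$$
It depends only on the past of $V^0$. It contains all limit points of $P(z,V)$ and
$\overline{F_d(z,V)}$ as $(z,V)\to(E_0,V^0)$. Take an $m$-plane $Y\subset E^c(E_0,V^0)$ on
which $J$ is negative. Every plane in $\mathcal K$ is transversal to $Y\oplus E^s(E_0,V^0)$.
So $\mathcal K$ lies in an affine chart, and any chart containing $\mathcal K$ will do.
\end{proof}

By compactness of $\Omega$, we may shrink $D$ so that $P(\cdot,V)$ and $F_d(\cdot,V)$ are
bounded holomorphic maps of $D^+$ into some chart, for every $V$. Then they have boundary
values almost everywhere. So do $W^\pm(\cdot,V)$, which are their projections to $E^c$.

\begin{lem}\label{reflectionless}
$W^+(E+\ii0,V)=\overline{W^-(E+\ii0,V)}$ for almost every $(E,V)$ in $(Z\cap D)\times\Omega$.
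\end{lem}

\begin{proof}
Let $\Gamma:=\gamma_{d-m+1}+\dots+\gamma_d\ge0$. Since $\gamma_1+\dots+\gamma_d$ is
subharmonic, (D3) shows that $\Gamma$ is subharmonic on $D$ and harmonic off the real axis.
By the Riesz decomposition and Fatou's theorem, $\partial_\eps\Gamma(E+\ii\eps)$ has a
finite limit as $\eps\downarrow0$ for almost every $E$. If $E\in Z$, then
$\Gamma(E+\ii\eps)\to0$ by upper semicontinuity, so $\Gamma(E+\ii\eps)/\eps$ has the same
limit. Fix such an $E$, at which moreover $W^\pm(E+\ii0,V)$ exist for almost every $V$.
Write $z=E+\ii\eps$.

Put $K:=A(E,V)^{-1}A(E+\ii\eps/2,V)$. This symplectic map replaces $u(-r)$ by
$u(-r)-\ii\eps u(0)/2$ and changes nothing else. By \eqref{current}, for $u\in W^\pm(z,V)$,
$$
J(KU)=J(U)-\frac\eps2|u(0)|^2=\pm\eps\Big(\frac12|u(0)|^2+\sum_{\pm n>0}|u(n)|^2\Big).
$$
Thus $J(U)\ge c\eps|U|^2$ on the two planes $KW^+$ and $\overline{KW^-}$. Take the singular
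value decomposition of the pairing $J$ between them. It gives bases $\psi_i$ of $W^+$ and
$\phi_i$ of $W^-$ such that $(K\psi_i)$ and $(\overline{K\phi_i})$ are $J$-orthonormal and
$$
[\psi_i,\phi_j]=2\ii\,s_i\delta_{ij},\qquad s_i>0 .
$$
Write $a_i:=|\psi_i(0)|^2+|\phi_i(0)|^2$ and $a:=\sum_ia_i$.

\medskip
\noindent{\bf Claim 1:} $\EE a\le4\Gamma/\eps$, \ $4\,\partial_\eps\Gamma\le\EE\sum_ia_i/s_i$ \
and \ $s_i\ge1-C\eps$.

\noindent$\lhd$ Let $B$ be the Gram matrix of the vectors $\psi_i(0)\in\C^b$. In the basis
$\psi_i$, the form $J$ has the matrix $I+\eps B/2$ at time $0$ and $I-\eps B/2$ at time $1$.
The exponents on $W^+$ have sum $-\Gamma$. Computing them in the metric $J$, we get
$$
2\Gamma=\EE\log\frac{\det(I+\eps B/2)}{\det(I-\eps B/2)}\ge\eps\,\EE\tr B .
$$
The same holds for $W^-$. This gives the first inequality.

By \eqref{green}, $[A^{-1}(\partial_zA)U,U']=-u(0)\cdot u'(0)$. The projection onto $W^+$ is
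$\Pi U=\sum_i[U,\phi_i]\psi_i/(2\ii s_i)$. Hence
$$
|\tr(\Pi A^{-1}\partial_zA)|\le\sum_i\frac{|\psi_i(0)\cdot\phi_i(0)|}{2s_i}
\le\sum_i\frac{a_i}{4s_i},
$$
and (D3) gives the second inequality.

Let $X,X'$ be positive $m$-planes in a space of signature $(m,m)$. The $J$-orthogonal
complement of $X'$ is negative. So the $J$-orthogonal projection $U_1$ of $U\in X$ to $X'$
satisfies $J(U_1)\ge J(U)$, with equality only for $U\in X'$. Thus the singular values of
the pairing of $X$ and $X'$ are at least $1$, and the singular value $1$ corresponds to
$X\cap X'$. Now let $\pi$ be the projection onto $E^c(E,V)$ along $E^u(E,V)\oplus E^s(E,V)$.
It is $J$-orthogonal, and $|U-\pi U|\le C\eps|U|$ on our two planes. So for $U,U'$ in their
union,
$$
|J(U,U')-J(\pi U,\pi U')|\le C\eps^2|U||U'|\le C\eps\,J(U)^{1/2}J(U')^{1/2}.
$$
Comparison with the projected planes gives the third inequality.\hfill$\rhd$
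\medskip

By Claim 1, $\EE a$ stays bounded as $\eps\downarrow0$, and
$\EE\sum_ia_i(1-1/s_i)\le4\Gamma/\eps-4\partial_\eps\Gamma\to0$. The negative terms of this
sum contribute $O(\eps)$. Therefore
\begin{equation}\label{defect}
\EE\sum_ia_i|1-1/s_i|\to0 .
\end{equation}

\noindent{\bf Claim 2:} For almost every $V$, the form $J$ is positive definite on
$W^+(E+\ii0,V)$ and on $\overline{W^-(E+\ii0,V)}$.

\noindent$\lhd$ Take $u\in W^+(z,V)$ with $|U(0)|=1$. For $-r\le n<r$,
$$
|u(n)|^2\le a(S^nV)J(KU(n))\le a(S^nV)\big(J(U(0))+C\eps\big).
$$
Summing, we get $1\le(J(U(0))+C\eps)\sum_{n=-r}^{r-1}a(S^nV)$. By Fatou's lemma the last sum
almost surely has a finite lower limit as $\eps\downarrow0$. The proof for $W^-$ is the
same.\hfill$\rhd$
\medskip

The integrand in \eqref{defect} is a continuous function of a pair of positive planes with
non-degenerate pairing. By Claim 2 and Fatou's lemma, it vanishes almost surely for the two
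boundary planes. Let $Y(V)$ be the $J$-orthogonal complement of $W^+\cap\overline{W^-}$ in
$W^+$, all taken at $E+\ii0$. It is spanned by the $\psi_i$ with $s_i>1$. So almost surely all
solutions in $Y(V)$ vanish at $0$. The family $Y$ is invariant, since $A(E,V)$ is real and
preserves $J$. Hence these solutions vanish at every site, and $Y(V)=\{0\}$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{determinism}.}\
We take $O=D^+$. Let $V^\pm$ have the same past. In the chart of Lemma \ref{chart}, write
$p(z,V)$ and $f(z,V)$ for the coordinates of $P(z,V)$ and $\overline{F_d(z,V)}$. They are
bounded harmonic functions on a smaller half disc $D_1^+$, uniformly for $V$ near $V^+$ or
$V^-$. By Lemma \ref{reflectionless}, for almost every such $V$,
$$
|p(z,V)-f(z,V)|\le C\omega(z),
$$
where $\omega$ is the harmonic measure of $\partial D_1^+\setminus Z$ in $D_1^+$. The left side
is continuous in $V$ and $\PP$ has full support, so the inequality also holds at $V^\pm$. But
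$f(z,V^+)=f(z,V^-)$ by (D1). Thus the bounded holomorphic function $p(\cdot,V^+)-p(\cdot,V^-)$
has boundary value zero on a set of positive measure. It vanishes identically, and \eqref{past}
extends to $D^+$ by analyticity.\hfill$\Box$

\section{Almost every hopping}\label{sec-hopping}

Let $\tau\in\C^d$ be the list of the diagonal entries of $T_0,\dots,T_{r-1}$.

\begin{thm}\label{thm-hopping}
Assume that for each $i\in\{1,\dots,b\}$ there are $V^{i,+},V^{i,-}\in\Omega$ with the same
past, whose $(i,i)$ entries differ at some site. Then $|\Sigma|=0$ for almost every
$\tau\in\R^d$.
\end{thm}

We first study the equation $H_Vu=0$ for complex $\tau$; the energy is absorbed in $T_0$. Let
$\mathcal U_m$ be the open set of $\tau$ at which the cocycle splits at level $m$. By
Proposition \ref{domination}, it is defined by the conditions $\gamma_d>0$ and, if $m<d$,
$\gamma_{d-m}>\gamma_{d-m+1}$. Put
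$$
\mathcal X_m:=\{\tau\in\mathcal U_m: P(V^{i,+})=P(V^{i,-})\text{ for all }i\}.
$$
By (D2), this is an analytic subset of $\mathcal U_m$.

\begin{prop}\label{no-interior}
$\mathcal X_m$ has empty interior.
\end{prop}

\subsection{Large parameters}

Let $(\Delta u)(n):=u(n+1)+u(n-1)$. On the $i$-th component, $H_V-V$ is a monic polynomial
$\prod_{j=1}^r(\Delta-x_{i,j})$ in $\Delta$. The map $x=(x_{i,j})\mapsto\tau$ is polynomial and
onto. So we may prove Proposition \ref{no-interior} with $x\in\C^d$ as the parameter.

Put $w_{i,1}:=u_i$ and $w_{i,j+1}:=(\Delta-x_{i,j})w_{i,j}$ for $j<r$. Then $H_Vu=0$ is
equivalent to
\begin{equation}\label{system}
w_\nu(n+1)+w_\nu(n-1)=x_\nu w_\nu(n)+(R_nw(n))_\nu,\qquad \nu=(i,j),
\end{equation}
where $R_n$ depends only on $V(n)$. We use the maximum norm on $\C^d$. Then $\|R_n\|\le C_0$,
with $C_0$ independent of $x$. Let $|x|_1\ge\dots\ge|x|_d$ be the ordered moduli of the $x_\nu$.

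\begin{lem}\label{gershgorin}
There is a constant $C_1$ such that $\big|\gamma_j-\log^+|x|_j\big|\le C_1$ for all $x$ and
$1\le j\le d$. The same bound holds for the exponents of every periodic potential over the
alphabet of $\Omega$.
\end{lem}

\begin{proof}
By Corollary \ref{consequences} (ii) it is enough to treat a potential of period $q$. Take
$\rho\ge4(C_0+1)$ such that no $|x_\nu|$ lies in $(\rho/4,4\rho)$.

Suppose that there is a Floquet solution whose multiplier has modulus $\rho^q$. Choose $(n,\nu)$
maximizing $\rho^{-n}|w_\nu(n)|$. If $|x_\nu|\ge4\rho$, then \eqref{system} at $n$ gives
$|x_\nu|\le\rho+\rho^{-1}+C_0$. If $|x_\nu|\le\rho/4$, then \eqref{system} at $n-1$ gives
$\rho\le|x_\nu|+\rho^{-1}+C_0$. Both are impossible.

This argument also applies with $sR_n$, $0\le s\le1$, in place of $R_n$. So the number of
multipliers of modulus greater than $\rho^q$ is the same as for $s=0$, namely
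$\#\{\nu:|x_\nu|>\rho\}$. The lemma follows, since the admissible values of $\log\rho$ have
bounded gaps.
\end{proof}

Let $n_i\ge0$ be the first site where the $(i,i)$ entries of $V^{i,\pm}$ differ. Put
$\kappa:=2\max_in_i+2$.

\begin{lem}\label{born}
Fix $c>0$. If $\rho:=|x|_d$ is large enough and $|x|_j\ge c\rho^\kappa$ for all $j<d$, then
$x\notin\mathcal X_m$.
\end{lem}

\begin{proof}
We may assume $x\in\mathcal U_m$. Reordering the roots of one component does not change $\tau$.
So we may also assume that the smallest root is $x_\ast$, with $\ast=(i,1)$ for some $i$.

By Lemma \ref{gershgorin} the exponent $-\gamma_d$ is simple. So $G_d\cap F_{d+1}$ is a continuous
invariant line bundle inside $W^+$. Let $V\in\Omega$, let $\psi$ span this line, and let $w$ be the
corresponding solution of \eqref{system}. By unique ergodicity its growth rate is $-\gamma_d$ at
both ends. Hence, with $\Theta:=2e^{C_1}$, the norm
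$$
\|w\|:=\sup_n\Theta^{-|n|}\rho^n|w(n)|
$$
is finite. For $\nu\ne\ast$, \eqref{system} gives
$\|w_\nu\|\le C\rho\|w\|/|x_\nu|\le C\rho^{1-\kappa}\|w\|$. For $\tilde w(n):=x_\ast^nw_\ast(n)$ it
gives
$$
|\tilde w(n)-\tilde w(n-1)|\le C\rho^{-1}\Theta^{|n|}\|w\|.
$$
By summation, $|\tilde w(n)-\tilde w(0)|\le C\rho^{-1}\Theta^{|n|}\|w\|$. Thus
$\|w\|\le2|w_\ast(0)|$ for large $\rho$, and we normalize $w_\ast(0)=1$. For $n\ge0$ we obtain
$$
\psi_i(n)=x_\ast^{-n}\big(1+O(\Theta^n/\rho)\big),\qquad
\psi_l(n)=O\big(\rho^{1-\kappa}(\Theta/\rho)^n\big)\quad(l\ne i).
$$

Apply this to $V^{i,+}$ and $V^{i,-}$. Let $\beta\neq0$ be the difference of their $(i,i)$ entries
at $n_i$. The sum in Lemma \ref{relation} equals
$$
x_\ast^{-2n_i}\big(\beta+O(1/\rho)\big)+O(\rho^{1-\kappa}),
$$
which is not zero for large $\rho$.
\end{proof}

\subsection{Moving the multipliers}

We now join any point of $\mathcal U_m$ to the region of Lemma \ref{born}. The use of a proper
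polynomial map is borrowed from inverse eigenvalue problems, see \cite{Fr}.

\medskip
\noindent{\bf Proof of Proposition \ref{no-interior}.}\
If $\mathcal X_m$ has an interior point $x^0$, then it contains the whole component of
$\mathcal U_m$ through $x^0$. We show that this component contains a point outside $\mathcal X_m$.

Choose $\eta\in(0,1)$ such that, at $x^0$, we have $\gamma_d\ge10\eta$ and, if $m<d$,
$\gamma_{d-m}-\gamma_{d-m+1}\ge10\eta$. Put $\kappa_d:=1$ and $\kappa_j:=\kappa$ for $j<d$. Fix a
large $s_1$, and define the compact set
$$
\mathcal B:=\{x:\log^+|x|_1\le\gamma_1(x^0)+\kappa s_1+C_1+2\}.
$$
By Corollary \ref{consequences} (ii), choose a potential of some period $q$ with
$|\gamma_j^{\rm per}-\gamma_j|<\eta$ on $\mathcal B$.

The characteristic polynomial of its monodromy matrix is monic and reciprocal of degree $2d$. Its
$d$ free coefficients define a polynomial map $\Phi:\C^d\to\C^d$ of the variable $x$. By Lemma
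\ref{gershgorin}, $\Phi$ is proper. So it has finite fibres and is open. Consequently, if
$\mathcal W$ is open and connected, every component of $\Phi^{-1}(\mathcal W)$ is mapped onto
$\mathcal W$.

Let $\mu_j^{\pm1}$, with $|\mu_1|\ge\dots\ge|\mu_d|>1$, be the multipliers at $x^0$. Consider the
path of polynomials with roots
$$
(\mu_je^{sq\kappa_j})^{\pm1},\qquad0\le s\le s_1 .
$$
Along it, neither $\gamma_d^{\rm per}$ nor any difference
$\gamma_j^{\rm per}-\gamma_{j+1}^{\rm per}$ decreases. Take a connected open neighbourhood
$\mathcal W$ of the path, so small that the exponents of each of its points are within $\eta$ of
those of a point of the path. Let $\mathcal C$ be the component of $\Phi^{-1}(\mathcal W)$
containing $x^0$.

By Lemma \ref{gershgorin}, $\mathcal C\subset\mathcal B$. Hence $\mathcal C\subset\mathcal U_m$, by
the choice of $\eta$. Some $x\in\mathcal C$ is mapped to the end of the path. By Lemma
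\ref{gershgorin} it satisfies $\log|x|_j=\kappa_js_1+O(1)$, with an error bounded independently of
$s_1$. For large $s_1$, Lemma \ref{born} gives $x\notin\mathcal X_m$.\hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{thm-hopping}.}\
Write $\tau_z$ for the parameter obtained from $\tau$ by replacing $T_0$ with $T_0-zI$. If $\tau$ is
real and $|\Sigma|>0$, then Proposition \ref{determinism} gives $\tau_z\in\mathcal X_m$ for some $m$
and some $z\in\Q+\ii\Q$. Locally, $\mathcal X_m$ lies in the zero set of a non-zero holomorphic
function. Such a zero set meets each translate of $\R^d$ in a null set. There are only countably
many pairs $(m,z)$.\hfill$\Box$

\section{Almost every frequency}\label{sec-frequency}

In this section the hopping is fixed and scalar: $T_k=t_kI$ for $1\le k\le r$, with $t_r=1$, and
$T_0=0$. Let $\alpha$ be irrational and
\begin{equation}\label{step}
v(\theta):=v_0+\sum_{j=0}^\ell\lfloor\theta-j\alpha\rfloor\Lambda_j,\qquad
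\sum_{j=0}^\ell\Lambda_j=0,
\end{equation}
where $v_0$ and the $\Lambda_j$ are real symmetric matrices and $\Lambda_0,\Lambda_\ell\ne0$. This is
a $1$-periodic step function. Up to a shift, every non-constant function of finitely many letters of
the Sturm sequence has this form.

Put $V_\theta(n):=v(\theta+n\alpha)$, and let $V_{\theta-}$ be its left limit in $\theta$. These
sequences form an aperiodic minimal subshift $\Omega$. It is a sliding block factor of a Sturmian
subshift, so it satisfies (B).

\begin{thm}\label{thm-frequency}
Assume \eqref{arith}. Assume that $\bar v:=\int_0^1v$ has simple eigenvalues, and that each of its
real eigenvectors $e$ satisfies $e\cdot\Lambda_0e\ne0$ and $e\cdot\Lambda_\ell e\ne0$. Then
$|\Sigma|=0$, and $H_{V_\theta}$ has no eigenvalues for almost every $\theta$.
\end{thm}

\subsection{Two periodic potentials}

By \eqref{arith} there is a sequence of reduced fractions $p/q$ with $\gcd(q,r)=1$ and $q\to\infty$,
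such that $\delta:=q\alpha-p$ satisfies $q\delta\to0$. We take $q$ large in this sequence. The
constants $c,C$ do not depend on $q$. Put
$$
\sigma:={\rm sign}\,\delta,\qquad N:=\lfloor1/(10|\delta|)\rfloor,\qquad\text{so that }N/q\to\infty .
$$
Define $v_q$ by \eqref{step} with $p/q$ in place of $\alpha$, and set
$$
V^L(n):=v_q\Big(\frac{np}q-\frac\sigma{2q}\Big),\qquad
V^R(n):=v_q\Big(\frac{np}q+\frac\sigma{2q}\Big).
$$
These sequences are $q$-periodic and are shifts of each other. Their common mean is
$\bar v_q:=\int_0^1v_q$, which tends to $\bar v$. Moreover
\begin{equation}\label{difference}
V^R(n)-V^L(n)=\begin{cases}\sigma\Lambda_n,&0\le n\le\ell,\\0,&\ell<n<q.\end{cases}
\end{equation}

For $\theta=s\delta/q$ we have
$$
\theta+(n-j)\alpha=\frac{(n-j)p}q+\frac{(s+n-j)\delta}q .
$$
If $-2N\le s\le1/2$, $|n|\le N$ and $0\le j\le\ell$, the last term has modulus less than $1/(2q)$.
It affects the integer part only when $q$ divides $n-j$, and then only through its sign. So with
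$\theta_0:=\delta/(2q)$ and $\theta_1:=-2N\delta/q$,
\begin{equation}\label{agree}
V_{\theta_0}=V^R\ \text{ on }[0,N],\qquad V_{\theta_1}=V^L\ \text{ on }[-N,N].
\end{equation}
In particular $V^L,V^R\in\Omega^{(N)}$.

\subsection{A substitute for the Fricke--Vogt invariant}

The matrices $M^L:=A_q(z,V^L)$ and $M^R:=A_q(z,V^R)$ are conjugate. A {\it labelling} is an
enumeration $\mu=(\mu_{\pm1},\dots,\mu_{\pm d})$ of their eigenvalues with $\mu_{-j}=\mu_j^{-1}$. Let
$Q_j^L$ and $Q_j^R$ be the adjugate matrices of $\mu_j-M^L$ and $\mu_j-M^R$. Each has rank at most
one, and its range lies in the eigenspace of $\mu_j$. Define
$$
\mathcal D(z,\mu):=\det\Big(Q_1^L+Q_1^R+\sum_{j=2}^d\big(Q_{-j}^L+Q_j^R\big)\Big),\qquad
\mathcal R_q(z):=\prod_\mu\mathcal D(z,\mu).
$$
The product runs over the $2^dd!$ labellings obtained from a fixed one by signed permutations.

The product is a symmetric polynomial in the numbers $\mu_j+\mu_j^{-1}$, with coefficients polynomial
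in the entries of $M^L$ and $M^R$. Hence it is a universal polynomial in these entries. So
$\mathcal R_q$ is a polynomial in $z$, and
\begin{equation}\label{degree}
\deg\mathcal R_q\le Cq .
\end{equation}

\begin{lem}\label{small}
If $|\Sigma|>0$, there is a closed disc $O'$, independent of $q$, on which
$|\mathcal R_q|\le e^{Cq-cN}$.
\end{lem}

\begin{proof}
Take a closed disc $O'$ in the set $O$ of Proposition \ref{determinism}, and let $z\in O'$. By (D2)
the splitting extends to $V^L$ and $V^R$ for large $q$, with uniform constants.

\medskip
\noindent{\bf Claim:} $\dist(P(V_{\theta_0}),P(V_{\theta_1}))\le Ce^{-cN}$.

\noindent$\lhd$ Consider the arc $\{s\delta/q:-2N\le s\le1/2\}$ of $\R/\Z$. It contains no point
$i\alpha$ with $1\le i\le N$, because
$$
i\alpha-s\delta/q=ip/q+(i-s)\delta/q\quad\text{and}\quad0<(i-s)|\delta|<1 .
$$
Cut the arc at the points $-i\alpha$, $0\le i\le N$. On each piece, the restriction of $V_\theta$ to
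$[-N+\ell,N-\ell]$ is constant. So by (D2), $P$ varies there by at most $Ce^{-cN}$, and this includes
the one-sided limits at the ends. At a cut point, $V_\theta$ and $V_{\theta-}$ have the same past. So
$P$ has no jump there, by \eqref{past}. There are at most $N+2$ pieces.\hfill$\rhd$
\medskip

The space $X:=P(V_{\theta_0})+G_d(V_{\theta_0})$ has dimension $2d-m$. By \eqref{agree}, (D2) and the
claim, every unit vector of $P(V^L)$ or of $G_d(V^R)$ is within $Ce^{-cN}$ of $X$.

Choose a labelling with $1>|\mu_1|\ge\dots\ge|\mu_d|$. Then $\mu_1,\dots,\mu_m$ are the eigenvalues on
$W^+$. The matrices $Q_j^R$ with $j\ge1$ have range in $G_d(V^R)$. The matrix $Q_1^L$ and the matrices
$Q_{-j}^L$ with $j>m$ have range in $P(V^L)$. There remain $m-1$ terms of rank at most one. All terms
have norm at most $e^{Cq}$. So the matrix in the definition of $\mathcal D(z,\mu)$ is within
$e^{Cq-cN}$ of a matrix of rank at most $(2d-m)+(m-1)<2d$. Hence $|\mathcal D(z,\mu)|\le e^{Cq-cN}$.
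The other factors of $\mathcal R_q$ have modulus at most $e^{Cq}$.
\end{proof}

\begin{lem}\label{leading}
$\mathcal R_q\ne0$, and its leading coefficient has modulus at least $c$.
\end{lem}

\begin{proof}
We fix $q$ and let $z\to+\infty$; the terms $O(\cdot)$ and $o(\cdot)$ may depend on $q$. Call a
quantity {\it regular} if its modulus is $\sim az^\beta$, where $\beta$ is real and $a$ is bounded
below by a positive constant independent of $q$. It is enough to show that each $\mathcal D(z,\mu)$
is regular.

Let $T(\xi):=\sum_kt_k(\xi^k+\xi^{-k})$, $\rho:=z^{1/r}$ and $\zeta:=e^{2\pi\ii/r}$. The roots of
$T(\xi)=z$ are $\xi_k^{\pm1}$, $0\le k<r$, where $\xi_k\sim\zeta^k\rho$. Introduce coordinates
$x=(x_k)$ and $y=(y_k)$ in $(\C^b)^r$ by
$$
u(n+s)=\sum_k\big(\xi_k^sx_k(n)+\xi_k^{-s}y_k(n)\big),\qquad-r\le s<r .
$$
Put $\omega_k:=\xi_kT'(\xi_k)\sim rz$. In these coordinates
\begin{equation}\label{form}
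[U,U']=\sum_k\omega_k\,(y_k\cdot x'_k-x_k\cdot y'_k).
\end{equation}
Let $\Xi:={\rm diag}(\xi_kI)$, and let $\mathcal V_n$ be the block matrix with $(k,k')$ block
$V(n)/\omega_k$. Pairing a solution with the free solutions in \eqref{green}, we obtain
\begin{align*}
x(n+1)&=\Xi\big(x(n)-\mathcal V_n(x(n)+y(n))\big),\\
y(n+1)&=\Xi^{-1}\big(y(n)+\mathcal V_n(x(n)+y(n))\big).
\end{align*}
Hence the graphs $y=X_nx$ and $x=Y_ny$ are invariant if and only if
\begin{equation}\label{riccati}
X_{n+1}=\Xi^{-1}g(X_n,\mathcal V_n)\Xi^{-1},\qquad
Y_n=g(\Xi^{-1}Y_{n+1}\Xi^{-1},\mathcal V_n),
\end{equation}
where $g(X,\mathcal V):=(X+\mathcal V(I+X))(I-\mathcal V(I+X))^{-1}$. For large $z$ these recursions
contract the unit ball. So for $V^L$ and for $V^R$ they have $q$-periodic solutions, which are
$O(1/z)$. We call the two graphs {\it expanding} and {\it contracting}.

\medskip
\noindent{\bf Claim 1:} Let $\eps_1:=\rho^{-2(q-\ell)}/(rz)$ and $\eps_2:=1/(rz)$. Then
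$$
X_0^L-X_0^R=\eps_1(B_1+o(1)),\qquad Y_0^L-Y_0^R=\eps_2(B_2+o(1)),
$$
where every block of $B_1$ is $\Lambda_\ell$ times a number of modulus one, and every block of $B_2$
is $-\sigma\Lambda_0$.

\noindent$\lhd$ For arguments of size $O(1/z)$, the derivative of $g(X,\mathcal V)$ differs from that
of $X+\mathcal V$ by $O(1/z)$. Also, $\Xi/\rho$ tends to a unitary matrix. So $Y_0=\mathcal V_0+o(1/z)$,
and \eqref{difference} gives the second formula. Since $X_\ell=o(1/z)$, we have
$$
X_{\ell+1}^L-X_{\ell+1}^R=\Xi^{-1}\big(\mathcal V_\ell^L-\mathcal V_\ell^R+o(1/z)\big)\Xi^{-1}.
$$
For $\ell<n<q$ the two potentials agree. So each further step multiplies the difference by $\Xi^{-1}$
on both sides, up to a relative error $O(1/z)$ in norm. Finally, $X_q=X_0$.\hfill$\rhd$
\medskip

Let $w_1,\dots,w_b$ be the eigenvalues of $\bar v_q$, with real unit eigenvectors $e_1,\dots,e_b$. Let
$f_{k,i}\in(\C^b)^r$ have $e_i$ in the $k$-th place and zeros elsewhere.

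\medskip
\noindent{\bf Claim 2:} For both potentials, the monodromy matrix has on the expanding graph the
eigenvalues
$$
\xi_k^q\Big(1-\frac{qw_i}{rz}+o(1/z)\Big),
$$
with eigenvectors tending to $(f_{k,i},0)$. Their inverses have eigenvectors in the contracting graph
tending to $(0,f_{k,i})$.

\noindent$\lhd$ In the coordinate $x$, the monodromy on the expanding graph is
$$
\Xi^q\Big(I-\sum_{n=0}^{q-1}\Xi^{-n}\mathcal V_n\Xi^n+o(1/z)\Big).
$$
The $k$-th diagonal block of the sum is $q\bar v_q/\omega_k$. Since $\gcd(q,r)=1$, the limits
$\zeta^{kq}$ of $(\xi_k/\rho)^q$ are distinct. So a similarity $I+O(1/z)$ removes the off-diagonal
blocks, and changes the diagonal blocks by a relative error $O(z^{-2})$. As the $w_i$ are distinct,
the first statement follows. In the same way, the contracting graph carries the eigenvalues
$\xi_k^{-q}(1+qw_i/(rz)+o(1/z))$, with eigenvectors tending to $(0,f_{k,i})$.\hfill$\rhd$
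\medskip

Since $\bar v_q\to\bar v$, Claim 2 shows that all differences $\mu_j-\mu_l$, $j\neq l$, are regular.
Fix a labelling, and let $\phi_j^L,\phi_j^R$ be the eigenvectors of Claim 2. For both potentials,
$$
Q_j=\prod_{l\ne j}(\mu_j-\mu_l)\ \frac{[\,\cdot\,,\phi_{-j}]}{[\phi_j,\phi_{-j}]}\ \phi_j .
$$
The determinant of a sum of $2d$ matrices of rank one is the determinant of their column vectors times
that of their row vectors. By \eqref{form}, $[\cdot,\cdot]/(rz)$ tends to the standard symplectic
form, and $[\phi_j,\phi_{-j}]/(rz)\to\pm1$. So up to regular factors, $\mathcal D(z,\mu)$ equals
$\mathcal E(\mu)\mathcal E(\mu^{-1})$, where, in the coordinates $(x,y)$,
$$
\mathcal E(\mu):=\det\big(\phi_1^L,\phi_{-2}^L,\dots,\phi_{-d}^L,\phi_1^R,\dots,\phi_d^R\big).
$$

It remains to show that $\mathcal E(\mu)$ is regular for every labelling. Apply to all columns the
inverse of the matrix $\left(\begin{smallmatrix}I&Y_0^R\\X_0^R&I\end{smallmatrix}\right)$, which tends
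to the identity. By the two claims, the eigenvectors attached to $f=f_{k,i}$ take the form
$$
\begin{array}{c|cc}
&\text{expanding}&\text{contracting}\\ \hline
R&(f+o(1),\,0)&(0,\,f+o(1))\\
L&\big(f+o(1),\,\eps_1(B_1f+o(1))\big)&\big(\eps_2(B_2f+o(1)),\,f+o(1)\big).
\end{array}
$$
Let $f_j$ be the vector attached to $\mu_{\pm j}$. The $f_j$ form a real orthonormal basis. For
$j\ge2$, exactly one of $\phi_{-j}^L$ and $\phi_j^R$ is contracting.

Assume first that $\phi_1^L,\phi_1^R$ are expanding. Divide the last $d$ rows by $\eps_1$, and multiply
the $d-1$ contracting columns by $\eps_1$. The resulting matrix converges. The columns of its limit are
$(f_1,B_1f_1)$, $(f_1,0)$ and, for $j\ge2$, $(f_j,\ast)$ and $(0,f_j)$. Hence, if $f_1=f_{k,i}$,
$$
|\mathcal E(\mu)|\sim\eps_1|f_1\cdot B_1f_1|=\eps_1|e_i\cdot\Lambda_\ell e_i| .
$$
If $\phi_1^L,\phi_1^R$ are contracting, we exchange the roles of $x$ and $y$ and get
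$|\mathcal E(\mu)|\sim\eps_2|e_i\cdot\Lambda_0e_i|$. Both expressions are regular, by the assumption on
$\bar v$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm-frequency}.}\
Suppose $|\Sigma|>0$. By Cauchy's estimate, \eqref{degree} and Lemma \ref{leading}, we have
$\max_{O'}|\mathcal R_q|\ge e^{-Cq}$. Since $N/q\to\infty$, this contradicts Lemma \ref{small}.

Eigenvalues are excluded by Gordon's argument \cite{Go}. Outside a set of phases of measure
$O(q|\delta|)$, we have $V_\theta(n+q)=V_\theta(n)$ for $|n|\le2dq$. So almost every $\theta$ has this
property for infinitely many $q$. For such $q$, a solution satisfies $U(jq)=A_q^jU(0)$ for $|j|\le2d$.
Divide the Cayley--Hamilton identity for $A_q$ by its term with the largest coefficient. This gives
$$
|U(0)|\le\sum_{0<|j|\le2d}|U(jq)| .
$$
For a square summable solution the right side tends to zero, so $U(0)=0$.\hfill$\Box$

\section{Proof of the main theorems}\label{sec-proof}

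By Sect.~\ref{sec-cocycle}, the statements on Cantor sets and on the DOS follow from $|\Sigma|=0$.
Dividing \eqref{sturm} by $t_r$ brings it to the form \eqref{general} with $b=1$.

\medskip
\noindent{\bf Proof of Theorem \ref{main-B}.}\
An aperiodic subshift contains arbitrarily long words with two different extensions to the right. By
compactness, it contains two sequences with the same past which differ at $0$. So Theorem
\ref{thm-hopping} applies. The scalar $T_0$ only translates the spectrum, so the first statement follows
by Fubini's theorem.

Let $r=2$, and suppose that uncountably many $t_1$ are exceptional. By Proposition \ref{determinism},
there are $m$ and a disc $O$ with rational centre and radius such that $(-z,t_1)\in\mathcal X_m$ for all
$z\in O$ and uncountably many $t_1$. One of these values of $t_1$ is a limit of others. By the identity
theorem in $t_1$, the set $\mathcal X_m$ has an interior point. This contradicts Proposition
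\ref{no-interior}.\hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}\
After a shift, the potential is given by \eqref{step} with
$v(\theta)=\lambda\lfloor\theta\rfloor-\lambda\lfloor\theta-\alpha\rfloor$. So (i) follows from Theorem
\ref{thm-frequency}. Condition \eqref{arith} holds for almost every $\alpha$ by the theorem of Duffin and
Schaeffer \cite{DS}, applied to the function which equals $1/(q\log q)$ for $\gcd(q,r)=1$ and $0$
otherwise. Part (ii) follows from Theorem \ref{main-B} if $r\ge2$, and is the theorem of \cite{BIST} if
$r=1$.

For (iii), suppose $|\Sigma|>0$, and take $E_0$ and $D^+$ as in Sect.~\ref{sec-kotani}. The difference
$V_0-V_{0-}$ equals $\lambda$ at $0$ and $-\lambda$ at $1$, and vanishes elsewhere. Moreover
$V_{0-}(n)=V_0(1-n)$. The reflection $n\mapsto1-n$ preserves $\Omega$ and reverses time, so it maps
$W^-(V_0)$ onto $W^+(V_{0-})$. Thus for $z\in D^+$, Lemma \ref{relation} gives
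$$
\psi(0)\phi(1)=\psi(1)\phi(0)\qquad\text{for }\psi\in W^+(V_0),\ \phi\in W^-(V_0).
$$
So some non-zero solution in $E^c(z,V_0)$ vanishes at $0$ and $1$. Letting $z\to E_0$, we obtain such a
solution $u$ in $E^c(E_0,V_0)$. By Furman's theorem it grows subexponentially.

Put $R:=2|\lambda|+8$ and $\|u\|:=\sup_nR^{-|n-1/2|}|u(n)|\in(0,\infty)$. Since $E_0\in\Sigma$ and
$\|H-V\|\le3$, we have $|E_0-V_0(n)|\le|\lambda|+3$. Solve the equation at $n$ for $u(n+1)$ if $n\ge1$, and
for $u(n-1)$ if $n\le0$. We get
$$
\|u\|\le\Big(\frac{|\lambda|+4}R+2\sum_{k\ge2}|t_k|R^{k-1}\Big)\|u\|<\|u\|,
$$
a contradiction.\hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{main-strip}.}\
(i) If $\mathsf Ke=we$ and $\Lambda e=0$ with $e\neq0$, then $H$ acts as $\Delta+w$ on
$\ell^2(\Z)\otimes e$. So $[w-2,w+2]\subset\Sigma$.

Otherwise we use Theorem \ref{thm-frequency} with $r=\ell=1$ and $\Lambda_0=-\Lambda_1=\Lambda$. For
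$r=1$, \eqref{arith} says exactly that $\alpha$ is not of bounded type. The mean
$\bar v=\mathsf K+\alpha\Lambda$ is a Jacobi matrix, so its eigenvalues are simple. If a real eigenvector
$e$ had $e\cdot\Lambda e=0$, then $\Lambda e=0$ because $\Lambda\ge0$, and $e$ would be an eigenvector of
$\mathsf K$ in $\ker\Lambda$. So the theorem applies. The last statement holds because the first entry of
an eigenvector of a Jacobi matrix is never zero.

(ii) Apply Theorem \ref{thm-hopping} with $r=1$ and $T_0={\rm diag}(c_1,\dots,c_b)$, putting the
off-diagonal part of $\mathsf K$ into $V$. The pair $V_0,V_{0-}$ serves for every $i$.\hfill$\Box$

\end{document}
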